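\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\setcond}[2]{\left\{ #1 \,:\, #2 \right\}}
\newcommand{\sprod}[2]{\langle #1, #2 \rangle}
\newcommand{\thmheader}[1]{{\upshape (#1.)}}

\newtheorem{nn}{}[section]
\newtheorem{lemma}[nn]{Lemma}
\newtheorem{theorem}[nn]{Theorem}
\newtheorem{cor}[nn]{Corollary}
\newtheorem{prop}[nn]{Proposition}
\newtheorem{example}{Example}
\theoremstyle{definition}
\newtheorem{REMARK}[nn]{Remark}
\newenvironment{remark}{\begin{REMARK}}{\hspace*{\fill}~$\square$\end{REMARK}}

\numberwithin{equation}{section}

\title{Star numbers of translative coverings by convex bodies}
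\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the star number of a covering of $\R^n$, that is, the largest number of its members that meet one member. Erd\H{o}s and Rogers~\cite{ER64} conjectured in 1964 that the star number is at least $2^{n+1}-1$, and proved this for lattice coverings by centrally symmetric convex bodies. We show that the conjecture fails by an exponential factor, even for translates of a single centrally symmetric convex body: in every sufficiently large dimension there is such a covering with star number $2^{n/2+o(n)}$. We further prove that the exponent $n/2$ is optimal among all translative coverings whose circumscribed ellipsoids form a covering of subexponential density. Finally, we give a second, independent counterexample with an explicit body, namely a Cartesian power of the seven-dimensional ball.
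\end{abstract}

\section{Introduction}

\paragraph{Star numbers of coverings.}
The \emph{star number} of a covering is the supremum, over its members, of the number of members that meet the given one. The given member is included in the count. We are concerned with \emph{translative coverings}, which have the form $(K+x)_{x \in X}$ for a convex body $K \subseteq \R^n$ and a set $X \subseteq \R^n$ with $K+X=\R^n$. Two translates $K+x$ and $K+x'$ meet if and only if $x'-x \in K-K$. Hence the star number of such a covering is
\begin{equation}\label{eq:star}
	\st(K,X) := \sup_{x \in X} \bigl| X \cap (x+K-K) \bigr|.
\end{equation}
If $X$ is a lattice, one speaks of a \emph{lattice covering}.

\begin{example}
In the covering of $\R$ by the intervals $[z,z+1]$ with $z \in \Z$, the star number is $3$. In an ordinary brick wall in $\R^2$ it is $7$. Lebesgue's brick-laying construction continues this pattern and gives a lattice covering of $\R^n$ by boxes with star number $2^{n+1}-1$.
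\end{example}

\paragraph{The conjecture of Erd\H{o}s and Rogers.}
Lebesgue's covering theorem says that the brick wall minimizes the number of members through a point. Erd\H{o}s and Rogers~\cite{ER64} conjectured that it also minimizes the star number: every covering of $\R^n$ by closed sets of uniformly bounded diameter should have star number at least $2^{n+1}-1$. The planar case is due to Boltyanskii~\cite{Bol}. Erd\H{o}s and Rogers went on to investigate translative coverings and obtained the following result, whose short proof we recall in the appendix.

\begin{prop}\label{prop:lattice}\thmheader{Erd\H{o}s and Rogers~\cite{ER64}}
Every lattice covering of $\R^n$ by a centrally symmetric convex body has star number at least $2^{n+1}-1$.
\end{prop}

Groemer~\cite{Gro} extended this bound to lattice arrangements of more general sets; see also Uhrin~\cite{Uhr}. In the opposite direction, it was shown in~\cite{ER64} that every centrally symmetric convex body admits a translative covering with star number $O(2^n n \log n)$. Thus the known bounds all point to the growth rate $2^n$. There is also a simple reason to expect this rate: the body $K-K$ in \eqref{eq:star} has at least $2^n$ times the volume of $K$, so a random translate of it contains on average at least $2^n$ points of $X$. To our knowledge, it has remained open whether the bound $2^{n+1}-1$ holds for all translative coverings. This is the question we answer.

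\paragraph{Lattices and unions of cosets.}
The proof of Proposition~\ref{prop:lattice} only uses the covering property at the points of $\frac12\Lambda$, where $\Lambda$ is the lattice. These points are very atypical. When the body is close to a ball, two members that cover a typical point have centers lying in almost orthogonal directions from that point, and only about $2^{n/2}$ neighbors of a member arise in this way. Our construction removes the other contacts by cutting small caps off the ball. This leaves holes, which we cover by further cosets of $\Lambda$. The main difficulty is that every new coset forces new caps to be removed from all members.

\paragraph{Our contributions.} The results of the paper are the following.
\begin{enumerate}[(i)]
	\item \emph{Counterexample with half the exponent.} For every sufficiently large $n$ there is a covering of $\R^n$ by translates of a centrally symmetric convex body with star number at most
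	\[
		2^{n/2} \exp\bigl(5\sqrt{n \ln n}\bigr).
	\]
	The set of translation vectors is a union of at most $3n$ cosets of a lattice, and the density is polynomial in $n$ (see Theorem~\ref{thm:main} and Corollary~\ref{cor:main}).

	\item \emph{Bodies close to the ball.} The conjecture fails exponentially even for bodies that lie between the concentric balls of radii $1-\varepsilon$ and $1$, for any fixed $0<\varepsilon<1$ (see Corollary~\ref{cor:main}).

	\item \emph{Matching lower bound.} Replace each member of a translative covering by the corresponding translate of a circumscribed ellipsoid. If the new covering has density $\theta$, then the original one has star number at least $2^{n/2}/\theta$ (see Theorem~\ref{thm:lower}). Together with (i), this determines the least star number under a subexponential bound on $\theta$, up to a factor $2^{o(n)}$ (see Corollary~\ref{cor:sharp}).

	\item \emph{Counterexample with an explicit body.} Large Cartesian powers of the seven-dimensional ball admit translative coverings with star number at most $(2-c)^n$, where $c>0$ is an absolute constant (see Theorem~\ref{thm:product}). The proof does not depend on (i).
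\end{enumerate}

Our counterexamples need large dimensions, and we do not determine the first dimension in which the bound fails. We also do not prove that $2^{n/2+o(n)}$ is optimal among all translative coverings.

The construction in (i) relies on Siegel's mean value theorem~\cite{Sie} and on the theorem of Ordentlich, Regev and Weiss on smooth lattice coverings~\cite{ORW}. Both are stated in the next section. Choosing translates at random and checking the covering property on a net is a classical device; see \cite{ER62,ER64,FK}.

\section{Preliminaries}

\paragraph{Notation and terminology.}
We write $\sprod{x}{y}$ for the standard scalar product, $\|x\|$ for the Euclidean norm and $B$ for the closed unit ball of $\R^n$. The volume is denoted by $\vol$, and $\kappa_n := \vol(B)$. A \emph{convex body} is a compact convex set with nonempty interior. It is \emph{symmetric} if $K=-K$, in which case $K-K=2K$. All lattices have full rank.

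For a convex body $K$ and a set $X \subseteq \R^n$, the (lower) \emph{density} of the family $(K+x)_{x \in X}$ is
\[
	\theta(K,X) := \vol(K) \, \liminf_{R \to \infty} \frac{|X \cap RB|}{\vol(RB)}.
\]
Suppose that $\st(K,X)$ is finite. Then no point lies in more than $\st(K,X)$ translates. Integrating over large balls, we see that $X$ has finitely many points in every bounded set, and that
\begin{equation}\label{eq:density-star}
	\theta(K,X) \le \st(K,X).
\end{equation}

\paragraph{Results on random lattices.}
By a \emph{random lattice of determinant $D$} we mean the dilate by $D^{1/n}$ of a unimodular lattice chosen according to the $\operatorname{SL}_n(\R)$-invariant probability measure.

\begin{theorem}\label{thm:siegel}\thmheader{Siegel~\cite{Sie}}
Let $n \ge 2$, let $\Lambda$ be a random lattice of determinant $D$ in $\R^n$ and let $g:\R^n \to \R$ be continuous with compact support. Then the expectation of $\sum_{w \in \Lambda \setminus \{0\}} g(w)$ equals $D^{-1} \int_{\R^n} g$.
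\end{theorem}

\begin{theorem}\label{thm:orw}\thmheader{Ordentlich, Regev and Weiss~\cite{ORW}}
Fix $\sigma,\eta>0$. For every $n$, let $\Lambda_n$ be a random lattice of determinant $D_n$ in $\R^n$ and let $K_n \subseteq \R^n$ be a convex body of volume $n^{3+\sigma} D_n$. With probability tending to $1$ as $n \to \infty$, every point of $\R^n$ lies in at least $(1-\eta)n^{3+\sigma}$ and at most $(1+\eta)n^{3+\sigma}$ of the translates $K_n+w$ with $w \in \Lambda_n$.
\end{theorem}

\section{Construction of coverings with small star number}

Throughout this section $n$ is sufficiently large, and
\[
	\delta := 8 \sqrt{\frac{\ln n}{n}} < 1.
\]

\paragraph{A lattice with uniform point counts.}
We need a lattice for which the number of points in a ball can be bounded independently of the center. The following lemma is derived from Theorems~\ref{thm:siegel} and~\ref{thm:orw} in the appendix.

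\begin{lemma}\label{lem:lattice}
For every sufficiently large $n$ there is a lattice $\Lambda \subseteq \R^n$ with $\det \Lambda = n^{-5}\kappa_n$ for which the following assertions hold:
\begin{enumerate}[(a)]
	\item $(1-n^{-2})B+\Lambda = \R^n$.
	\item $|(v+\Lambda) \cap B| \le 2n^5$ for every $v \in \R^n$.
	\item $|(v+\Lambda) \cap RB| \le n^8 R^n$ for every $v \in \R^n$ and every $R$ with $\sqrt2 \le R \le 4$.
\end{enumerate}
\end{lemma}

We fix such a lattice $\Lambda$ for the rest of the section.

\paragraph{Volume estimate for obtuse pairs.}
A pair $(u,u')$ of vectors is called \emph{obtuse} if $u,u' \in B$ and $\sprod{u}{u'} < -\delta$. For $a \in \{0,1,2\}$ and $v \in \R^n$ we define
\[
	S_a(v) := \setcond{u \in B}{(u,u') \text{ is obtuse for some } u' \in au+v+\Lambda}.
\]
The next lemma shows that these sets are small for \emph{every} $v$.

\begin{lemma}\label{lem:obtuse}
For all $a \in \{0,1,2\}$ and $v \in \R^n$ one has
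\[
	\vol(S_a(v)) \le 2n^{-11}\kappa_n = 2n^{-6} \det\Lambda.
\]
\end{lemma}
\begin{proof}
\emph{Case~1: $a=0$.} By Lemma~\ref{lem:lattice}(b) there are at most $2n^5$ candidates for $u'$. Fix one of them. We may assume $u' \ne 0$, and we put $h := -u'/\|u'\|$. If $(u,u')$ is obtuse, then $\sprod{u}{h} > \delta$, and so
\[
	\|u-\delta h\|^2 = \|u\|^2 - 2\delta\sprod{u}{h} + \delta^2 < 1-\delta^2.
\]
Thus $u$ lies in a fixed ball of volume $(1-\delta^2)^{n/2}\kappa_n \le \exp(-\delta^2 n/2)\kappa_n = n^{-32}\kappa_n$. It follows that $\vol(S_0(v)) \le 2n^{-27}\kappa_n$.

\emph{Case~2: $a \in \{1,2\}$.} Put $b := 1+a^2$ and $\gamma := \frac45\delta$. For $w \in v+\Lambda$, let $S^w$ be the set of all $u$ such that $(u,au+w)$ is obtuse. Then $S_a(v)$ is the union of the sets $S^w$. Let $u \in S^w$ and $u' := au+w$. Since $2a/b \ge 4/5$, we have
\[
	\|u+au'\|^2 \le b - 2a\delta \le b(1-\gamma).
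\]
We also have
\[
	\|u+au'\|^2 + \|w\|^2 = \|u+au'\|^2 + \|u'-au\|^2 = b\bigl(\|u\|^2+\|u'\|^2\bigr) \le 2b.
\]
Since $u+au' = bu+aw$, these two inequalities give
\[
	\|bu+aw\|^2 \le b\bigl(1-s(w)\bigr), \qquad \text{where} \qquad s(w) := \max\Bigl\{\gamma, \frac{\|w\|^2}{b}-1\Bigr\}.
\]
Hence $S^w$ is empty if $s(w)>1$. Otherwise it lies in a ball of radius $\sqrt{(1-s(w))/b}$.

Consider the numbers $s_l := \gamma + l/n$, where $l \ge 0$ is an integer and $s_l \le 1$. There are at most $n$ of them. Every $w$ with $S^w \neq \emptyset$ satisfies $s_l \le s(w) < s_l+1/n$ for one such $l$. For fixed $l$, these vectors $w$ lie in $RB$, where
\[
	R^2 := b(1+s_l+1/n) \in [2,16].
\]
By Lemma~\ref{lem:lattice}(c), the total volume of the corresponding sets $S^w$ is at most
\begin{align*}
	n^8 R^n \Bigl(\frac{1-s_l}{b}\Bigr)^{n/2} \kappa_n
	& = n^8 \bigl((1+s_l+1/n)(1-s_l)\bigr)^{n/2} \kappa_n \\
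	& \le n^8 (1+1/n)^{n/2} (1-s_l^2)^{n/2} \kappa_n \\
	& \le 2n^8 \exp(-\gamma^2 n/2) \kappa_n.
\end{align*}
Since $\gamma^2 n/2 = 20.48 \ln n$, this is at most $2n^{-12}\kappa_n$. Summation over $l$ completes the proof.
\end{proof}

\paragraph{Choice of the cosets.}
Given $X \subseteq \R^n$, we call a vector $u$ \emph{clear with respect to $X$} if $\|u\| \le 1-n^{-2}$ and there is no $z \in X-X$ for which $(u,u-z)$ is obtuse. Clear vectors will survive the removal of caps.

\begin{lemma}\label{lem:cosets}
Let $Y \subseteq \R^n$ be a set of at most $(17n^2)^n$ points. Then there exist $t_1,\ldots,t_{3n} \in \R^n$ such that, for
\[
	X := \{t_1,\ldots,t_{3n}\} + \Lambda,
\]
every $y \in Y$ can be written as $y=x+u$, where $x \in X$ and $u$ is clear with respect to $X$.
\end{lemma}
\begin{proof}
Choose $t_1,\ldots,t_{3n}$ independently and uniformly from a fundamental parallelepiped of $\Lambda$, and fix $y \in Y$. For indices $i,j,k \in \{1,\ldots,3n\}$, not necessarily distinct, let $A(i,j,k)$ be the event that there is an obtuse pair $(u,u')$ with
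\begin{equation}\label{eq:event}
	u \in y-t_i+\Lambda \qquad \text{and} \qquad u' \in u-t_j+t_k+\Lambda.
\end{equation}
This event depends only on $t_i$, $t_j$ and $t_k$.

In the presence of the first condition in \eqref{eq:event}, the second one is equivalent to $u' \in au+v+\Lambda$, where
\[
	(a,v) =
	\begin{cases}
		(1,\,0) & \text{if } j=k, \\
		(2,\,t_k-y) & \text{if } j=i \ne k, \\
		(0,\,y-t_j) & \text{if } k=i \ne j, \\
		(1,\,t_k-t_j) & \text{if } i,j,k \text{ are distinct.}
	\end{cases}
\]
So $A(i,j,k)$ is the event $y-t_i \in S_a(v)+\Lambda$, and in each case $v$ does not involve $t_i$. Since $y-t_i$ is uniformly distributed modulo $\Lambda$, Lemma~\ref{lem:obtuse} yields
\begin{equation}\label{eq:conditional}
	\Pr\bigl( A(i,j,k) \bigm| (t_l)_{l \ne i} \bigr) \le 2n^{-6}.
\end{equation}

Suppose that $y$ has no representation of the required form. By Lemma~\ref{lem:lattice}(a), for every $i$ there is a vector $u \in y-t_i+\Lambda$ with $\|u\| \le 1-n^{-2}$. This vector is not clear. Hence, for every $i$, the event $A(i,j,k)$ occurs for some $j$ and $k$.

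We can therefore select triples $(i_1,j_1,k_1),\ldots,(i_n,j_n,k_n)$, one after the other, such that all events $A_s := A(i_s,j_s,k_s)$ occur and
\begin{equation}\label{eq:fresh}
	i_s \notin \{i_1,j_1,k_1,\ldots,i_{s-1},j_{s-1},k_{s-1}\} \qquad \text{for } s=1,\ldots,n.
\end{equation}
Indeed, at every step fewer than $3n$ indices are excluded.

Now fix any sequence of triples satisfying \eqref{eq:fresh}. The events $A_1,\ldots,A_{s-1}$ do not depend on $t_{i_s}$. Thus \eqref{eq:conditional} gives
\[
	\Pr(A_1 \cap \cdots \cap A_s) \le 2n^{-6} \Pr(A_1 \cap \cdots \cap A_{s-1}),
\]
and all $n$ events occur with probability at most $(2n^{-6})^n$. There are at most $(27n^3)^n$ sequences of triples. So the probability that some $y \in Y$ has no representation of the required form is at most
\[
	\bigl(17n^2 \cdot 27n^3 \cdot 2n^{-6}\bigr)^n = (918/n)^n,
\]
which is less than $1$ for $n>918$.
\end{proof}

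\paragraph{Removal of caps.} We can now construct the body.

\begin{theorem}\label{thm:main}\thmheader{Coverings with small star number}
Let $n$ be sufficiently large, let $\delta = 8\sqrt{(\ln n)/n}$ and let $\sqrt{(1+\delta)/2} \le r \le 1$. Then there exist a symmetric convex body $K \subseteq \R^n$ and a union $X$ of at most $3n$ cosets of a lattice for which the following assertions hold:
\begin{enumerate}[(a)]
	\item $K+X = \R^n$.
	\item $\st(K,X) \le 3n^9(2r)^n$.
	\item $rB \subseteq K \subseteq B$ and $\vol(K) \ge (1-2/n)\vol(B)$.
	\item $\theta(B,X) \le 3n^6$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\tau := 1/(8n^2)$, and let $Y$ be a maximal subset of $B$ whose points have pairwise distances greater than $\tau$. Then $B \subseteq Y+\tau B$. A comparison of volumes shows that $|Y| \le (1+2/\tau)^n \le (17n^2)^n$. Let $X = \{t_1,\ldots,t_{3n}\}+\Lambda$ be given by Lemma~\ref{lem:cosets}. We define
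\begin{align*}
	Z & := \setcond{z \in X-X}{2+2\delta < \|z\|^2 \le 4}, \\
	K_0 & := \setcond{u \in B}{\sprod{u}{z} \le \tfrac12\|z\|^2 - \tfrac{1}{4n^2} \ \text{ for all } z \in Z}, \\
	K & := \conv(K_0 \cup rB).
\end{align*}
Since $Z=-Z$, the set $K$ is a symmetric convex body, and $rB \subseteq K \subseteq B$.

We first show that
\begin{equation}\label{eq:clear-inside}
	u+\tau B \subseteq K_0 \qquad \text{for every $u$ that is clear with respect to $X$.}
\end{equation}
Let $u$ be clear and let $z \in Z$. If $u-z$ belonged to $B$, we would have
\[
	2\sprod{u}{u-z} = \|u\|^2+\|u-z\|^2-\|z\|^2 < -2\delta,
\]
and $(u,u-z)$ would be obtuse. Hence $\|u-z\|>1$. Together with $\|u\|^2 \le 1-n^{-2}$, this gives
\[
	2\sprod{u}{z} = \|z\|^2+\|u\|^2-\|u-z\|^2 < \|z\|^2-n^{-2}.
\]
For $h \in \tau B$ we have $\sprod{h}{z} \le 2\tau = \frac{1}{4n^2}$, and therefore $\sprod{u+h}{z} < \frac12\|z\|^2-\frac{1}{4n^2}$. Since also $\|u+h\| \le 1$, inclusion \eqref{eq:clear-inside} follows.

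\emph{(a):} By Lemma~\ref{lem:cosets} and \eqref{eq:clear-inside}, we have $B \subseteq Y+\tau B \subseteq X+K_0$. The set $X+K_0$ is invariant under $\Lambda$, and $B+\Lambda=\R^n$. Hence $X+K=\R^n$.

\emph{(b):} Let $z \in X-X$ and $\|z\|>2r$. We claim that $z/2 \notin K$. If $\|z\|>2$, this follows from $K \subseteq B$. Otherwise $z \in Z$, because $4r^2 \ge 2+2\delta$. Then the linear function $u \mapsto \sprod{u}{z}$ is strictly less than $\frac12\|z\|^2$ on $K_0$. On $rB$ it is at most $r\|z\| < \frac12\|z\|^2$. So it is strictly less than $\frac12\|z\|^2$ on $K$, which proves the claim.

Consequently, $X \cap (x+2K) \subseteq X \cap (x+2rB)$ for every $x \in X$. We apply Lemma~\ref{lem:lattice}(c) to each of the $3n$ cosets and obtain $\st(K,X) \le 3n \cdot n^8(2r)^n$.

\emph{(c):} It remains to estimate the volume. Every vector in $(1-n^{-2})B$ that is not clear lies in one of the $9n^2$ sets $S_1(t_k-t_j)$. By \eqref{eq:clear-inside} and Lemma~\ref{lem:obtuse},
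\[
	\vol(K) \ge \bigl((1-n^{-2})^n - 18n^{-9}\bigr)\kappa_n \ge (1-2/n)\kappa_n.
\]

\emph{(d):} We have $\theta(B,X) \le 3n\,\kappa_n/\det\Lambda = 3n^6$.
\end{proof}

\begin{cor}\label{cor:main}\thmheader{Failure of the Erd\H{o}s--Rogers bound}
\begin{enumerate}[(a)]
	\item For every sufficiently large $n$ there is a translative covering of $\R^n$ by a symmetric convex body with star number at most $2^{n/2}\exp\bigl(5\sqrt{n\ln n}\bigr)$.
	\item Let $0<\varepsilon\le\frac14$. For every sufficiently large $n$ there is a translative covering of $\R^n$ by a symmetric convex body $K$ with $(1-\varepsilon)B \subseteq K \subseteq B$ whose star number is at most $(2-\varepsilon)^n$.
\end{enumerate}
\end{cor}
\begin{proof}
For (a) we take $r=\sqrt{(1+\delta)/2}$ in Theorem~\ref{thm:main}. Then
\[
	(2r)^n = 2^{n/2}(1+\delta)^{n/2} \le 2^{n/2}\exp\bigl(4\sqrt{n\ln n}\bigr),
\]
and $3n^9 \le \exp\bigl(\sqrt{n \ln n}\bigr)$ for large $n$. For (b) we take $r=1-\varepsilon$, which is allowed for large $n$ because $3/4 > 1/\sqrt2$.
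\end{proof}

\begin{remark}
The set $X-X$ in Theorem~\ref{thm:main} has finitely many points in every bounded set. Hence $\st(K',X)=\st(K,X)$ for every convex body $K' \supseteq K$ that is close enough to $K$ in the Hausdorff metric. In particular, the body in Corollary~\ref{cor:main}(a) can be chosen to be a polytope, or to be smooth and strictly convex.
\end{remark}

\section{Lower bounds in terms of circumscribed ellipsoids}

\paragraph{Convex hulls of the translation vectors.}
For a translative covering $(K+x)_{x \in X}$ and a point $p \in \R^n$, let
\[
	X(p) := \setcond{x \in X}{p \in K+x}.
\]
The following lemma is a standard application of a fixed point theorem.

\begin{lemma}\label{lem:hulls}
Let $K+X=\R^n$ and $\st(K,X)<\infty$. Then for every $q \in \R^n$ there exists $p \in \R^n$ with $q \in \conv X(p)$.
\end{lemma}
\begin{proof}
For $p \in q+K$ define $\Phi(p) := q+\conv(p-X(p))$. This is a nonempty compact convex subset of $q+K$. Since $K$ is compact and $X$ has finitely many points in every bounded set, one has $X(p') \subseteq X(p)$ for all $p'$ sufficiently close to $p$. Hence $\Phi$ has a closed graph. By Kakutani's fixed point theorem~\cite{Kak}, there is a point $p$ with $p \in \Phi(p)$. This means that $q \in \conv X(p)$.
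\end{proof}

\paragraph{Optimality of the exponent.}
We combine Lemma~\ref{lem:hulls} with Maurey's method of approximating a convex combination by an average of few terms; see~\cite{Pis}.

\begin{theorem}\label{thm:lower}
Let $K \subseteq \R^n$ be a convex body, not necessarily symmetric, and let $E$ be an ellipsoid containing $K$. Suppose that $K+X=\R^n$ and that $N := \st(K,X)$ is finite. Then
\[
	\theta(E,X)\, N^{k-1} \ge k^{n/2} \qquad \text{for every integer } k \ge 1.
\]
\end{theorem}
\begin{proof}
After a common translation of $K$ and $E$ we can assume that $E=-E$. Let $\|\cdot\|_E$ be the Euclidean norm with unit ball $E$.

Let $q \in \R^n$. By Lemma~\ref{lem:hulls} there are a point $p$ and a probability distribution on $X(p)$ with mean $q$. Let $x_1,\ldots,x_k$ be independent samples from this distribution. Since $\|x_1-p\|_E \le 1$, we have
\[
	\mathbb{E}\, \Bigl\| \frac{x_1+\cdots+x_k}{k}-q \Bigr\|_E^2
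	= \frac1k\, \mathbb{E}\, \|x_1-q\|_E^2
	\le \frac1k\, \mathbb{E}\, \|x_1-p\|_E^2 \le \frac1k.
\]
So there exist $x_1,\ldots,x_k \in X(p)$ with
\begin{equation}\label{eq:maurey}
	q \in \frac{x_1+\cdots+x_k}{k} + k^{-1/2}E.
\end{equation}
Both $q$ and $x_1$ lie in $p-K$, so $\|q-x_1\|$ is at most the diameter $d$ of $K$. All the translates $K+x_i$ meet $K+x_1$. Thus, given $x_1$, there are at most $N^{k-1}$ possibilities for $(x_2,\ldots,x_k)$. Letting $q$ range over $RB$, we obtain from \eqref{eq:maurey} that
\[
	\vol(RB) \le |X \cap (R+d)B| \; N^{k-1} k^{-n/2}\vol(E).
\]
The assertion follows by letting $R \to \infty$.
\end{proof}

\begin{cor}\label{cor:sharp}
Let $(M_n)_{n \in \N}$ satisfy $M_n \ge 3n^6$ and $M_n = 2^{o(n)}$. Consider all translative coverings $(K+x)_{x\in X}$ of $\R^n$ such that $\theta(E,X) \le M_n$ for some ellipsoid $E \supseteq K$. The least star number among these coverings is $2^{n/2+o(n)}$.
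\end{cor}
\begin{proof}
Theorem~\ref{thm:lower} with $k=2$ gives the lower bound $2^{n/2}/M_n$. The covering used for Corollary~\ref{cor:main}(a) belongs to the class by Theorem~\ref{thm:main}(d), and it gives the upper bound.
\end{proof}

Without a restriction on the density we still obtain an exponential lower bound for bodies of bounded outer volume ratio.

\begin{cor}
Suppose that the convex body $K \subseteq \R^n$ lies in an ellipsoid of volume $\alpha^n\vol(K)$. Then every translative covering by $K$ has star number at least $\exp\bigl(n/(8\alpha^2)\bigr)$.
\end{cor}
\begin{proof}
Let $E$ be this ellipsoid and let $N$ be the star number, which we may assume to be finite. By \eqref{eq:density-star} we have $\theta(E,X) \le \alpha^n N$. Hence Theorem~\ref{thm:lower} yields $N^k \ge (k/\alpha^2)^{n/2}$. For $k := \lceil \ee\alpha^2 \rceil$ the right hand side is at least $\exp(n/2)$. Since $\alpha \ge 1$, we have $k \le 4\alpha^2$, and the assertion follows.
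\end{proof}

\paragraph{Comparison with balls and cubes.}
The body in Theorem~\ref{thm:main} has almost the full volume of the ball, but the ball itself does not reach the exponent $n/2$. Indeed, greedy coloring splits a covering with star number $N$ into $N$ packings. The upper bound of Kabatiansky and Levenshtein~\cite{KL} on the density of ball packings therefore gives $N \ge 2^{(0.599-o(1))n}$ for balls.

For cubes no exponential saving is possible at all. Given a covering with finite star number, enlarge one member slightly about its center. The vertices of the enlarged cube are covered by $2^n$ distinct members, and these meet the given member if the enlargement is small enough.

\section{Coverings by products of balls}

\paragraph{A weight with constant averages over unit balls.}
In this section the body is fixed in advance, and only the translation vectors are chosen. We take them from a nonuniform distribution which gives the same mass to every translate of the body.

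Let $D$ be the unit ball of $\R^7$ and let $\omega := \vol(D) > 1$. For $s>0$, let $\varphi(s)$ be the average of $\cos(sx_1)$ over $x \in D$. By the symmetry of $D$, for all $y \in \R^7$ and $\rho>0$,
\begin{equation}\label{eq:average}
	\frac{1}{\rho^7\omega}\int_{y+\rho D} \cos(sx_1)\, dx = \varphi(\rho s)\cos(sy_1).
\end{equation}

\begin{lemma}\label{lem:bessel}
There exists $s>0$ with $\varphi(s)=0$ and $-\frac12<\varphi(2s)<0$.
\end{lemma}
\begin{proof}
The function $\varphi(s)$ is a positive constant multiple of $s^{-7/2}J_{7/2}(s)$, where $J_{7/2}$ is the Bessel function. Moreover,
\[
	J_{7/2}(s) = \sqrt{\frac{2}{\pi s}}\,\bigl(\cos s+O(1/s)\bigr) \qquad \text{as } s \to \infty;
\]
see \cite[\S3.3 and \S7.21]{Wat}. So for every large integer $l$ there is a zero $s=(l+\frac12)\pi+O(1/l)$ of $\varphi$. At these zeros, $\cos(2s) \to -1$ as $l \to \infty$. Hence $\varphi(2s)$ is eventually negative, and it tends to $0$.
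\end{proof}

\paragraph{Random translates with respect to the product weight.}

\begin{theorem}\label{thm:product}
There is a constant $c>0$ such that, for every sufficiently large $m$ and $n:=7m$, the Cartesian power $C := D^m \subseteq \R^n$ admits a periodic translative covering with star number at most $(2-c)^n$.
\end{theorem}
\begin{proof}
Fix $s$ as in Lemma~\ref{lem:bessel} and put $\beta := -\varphi(2s)/2 \in (0,\frac14)$. We write points of $\R^n$ as $x=(x^1,\ldots,x^m)$ with $x^i \in \R^7$, and define
\[
	\psi_i(x) := \cos(sx^i_1), \qquad
	f(x) := \omega^{-m}\prod_{i=1}^m \bigl(1+\psi_i(x)\bigr), \qquad
	A := \Bigl\{ x \,:\, \sum_{i=1}^m \psi_i(x) \ge \frac m8 \Bigr\}.
\]
Let $\mu$ be the measure with density $f$ on $A$ and density $0$ elsewhere. We establish two estimates for $\mu$.

First, let $y \in \R^n$. Since $\varphi(s)=0$, equation \eqref{eq:average} shows that the restriction of $f$ to $y+C$ is a product probability density. With respect to it, $\psi_1,\ldots,\psi_m$ are independent and have variance at most $1$. Using $\cos^2 t=\frac12+\frac12\cos 2t$ and \eqref{eq:average}, we see that the mean of $\psi_i$ is
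\[
	\tfrac12+\tfrac12\varphi(2s)\cos(2sy^i_1) \ge \tfrac14.
\]
By Chebyshev's inequality, the complement of $A$ has probability at most $64/m$. Thus, for large $m$,
\begin{equation}\label{eq:mu-lower}
	\mu(y+C) \ge \tfrac12 \qquad \text{for every } y \in \R^n.
\end{equation}

Second, let $\rho := 2+2/n$. By continuity, $\varphi(\rho s) \le -\beta$ for large $m$. From \eqref{eq:average} and the inequality $1+t \le \exp(t)$ we get
\begin{equation}\label{eq:mu-upper}
	\mu(x+\rho C) \le \rho^n \prod_{i=1}^m \bigl(1+\varphi(\rho s)\psi_i(x)\bigr) \le \ee\, 2^n \exp(-\beta m/8) \qquad \text{for every } x \in A.
\end{equation}

Fix an integer multiple $L \ge 10$ of $2\pi/s$, independent of $m$. The measure $\mu$ is invariant under $L\Z^n$, and it gives mass at most $L^n$ to the torus $\R^n/L\Z^n$. Every translate of $\rho C$ projects injectively to this torus. Take a Poisson process of intensity $n^2\mu$ on the torus, and let $X \subseteq \R^n$ be its preimage. Almost surely $X \subseteq A$. Put $C' := (1+1/n)C$, so that $C'-C'=\rho C$.

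We check the covering property. Let $M := \lceil 3Ln \rceil$. Every point of $\R^n$ lies in $y+\frac1n C$ for some $y \in \frac LM\Z^n$. This grid has $M^n=\exp(O(n\log n))$ points modulo $L\Z^n$. By \eqref{eq:mu-lower}, for each of them the probability that $y+C$ misses $X$ is at most $\exp(-n^2/2)$. Hence $C'+X=\R^n$ with probability tending to $1$.

We now bound the star number. Put
\[
	\lambda := \ee\, n^2 2^n\exp(-\beta m/8) \ge n^2.
\]
A Poisson variable $P$ with mean at most $\lambda$ satisfies
\[
	\Pr(P \ge 3\lambda) \le \exp(-3\lambda)\,\mathbb{E}\exp(P) \le \exp\bigl((\ee-4)\lambda\bigr) \le \exp(-n^2).
\]
Count the points $x$ of the process that have at least $3\lambda$ other points in $x+\rho C$. By the Mecke formula \cite[Theorem~4.1]{LP}, their expected number is the integral over the torus, with respect to $n^2\mu$, of the probability that $x+\rho C$ contains at least $3\lambda$ points of $X$. By \eqref{eq:mu-upper}, this is at most $n^2L^n\exp(-n^2)$, which tends to $0$.

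Thus, for large $m$, there is a periodic set $X$ with $C'+X=\R^n$ and
\[
	\st(C',X) \le 1+3\lambda = 1+3\ee\, n^2\bigl(2\exp(-\beta/56)\bigr)^n.
\]
Rescaling by $(1+1/n)^{-1}$ turns this into a covering by $C$ with the same star number. Any $c$ with $0<c<2-2\exp(-\beta/56)$ has the asserted property.
\end{proof}

\appendix

\section{Proofs of Proposition~\ref{prop:lattice} and Lemma~\ref{lem:lattice}}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
Let $K=-K$ and $K+\Lambda=\R^n$. Then $2K+2\Lambda=\R^n$, so each of the $2^n-1$ nonzero classes of $\Lambda/2\Lambda$ contains a point $z \in 2K$. The point $-z$ is a second point of $2K$ in the same class. Together with the origin, this gives $|\Lambda \cap 2K| \ge 2^{n+1}-1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lattice}]
Let $\Lambda$ be a random lattice of determinant $n^{-5}\kappa_n$. We apply Theorem~\ref{thm:orw} with $\eta=\frac12$ twice: to $n^{-1/n}B$ with $\sigma=1$, and to $B$ with $\sigma=2$. Since $n^{-1/n} \le 1-n^{-2}$ for large $n$, assertions (a) and (b) hold with probability tending to $1$. It suffices to show that (c) holds with probability at least $\frac12$.

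Consider the $2n$ radii $\rho=(1+1/n)^l$ with $l=0,\ldots,2n-1$. The largest of them is at least $2\sqrt2$. For each such $\rho$ let
\[
	g_\rho(w) := \vol\bigl(\rho B \cap (\rho B+w)\bigr).
\]
Then $g_\rho(0)=\rho^n\kappa_n$ and $\int g_\rho=\rho^{2n}\kappa_n^2$. By Theorem~\ref{thm:siegel} and Markov's inequality, the sum of $g_\rho$ over $\Lambda\setminus\{0\}$ exceeds $4n^6\rho^{2n}\kappa_n$ with probability at most $1/(4n)$. Hence, with probability at least $\frac12$, all $2n$ radii satisfy
\begin{equation}\label{eq:second-moment}
	\sum_{w \in \Lambda} g_\rho(w) \le 5n^6\rho^{2n}\kappa_n.
\end{equation}
We show that this implies (c).

The function $F(x) := |(x+\Lambda) \cap \rho B|$ is $\Lambda$-periodic. If $P$ is a fundamental parallelepiped of $\Lambda$, then for every $v \in \R^n$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:shift}
	\sum_{w \in v+\Lambda} g_\rho(w) = \int_P F(x)F(x-v)\,dx \le \int_P F(x)^2\,dx = \sum_{w \in \Lambda} g_\rho(w).
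\end{equation}

Next, let $\|w\| \le \sqrt2\rho$. The set $\rho B \cap (\rho B+w)$ contains an $(n-1)$-dimensional ball of radius $\rho/\sqrt2$, centered at $w/2$ and orthogonal to $w$. It also contains the segment orthogonal to this ball with midpoint $w/2$ and half-length $(\sqrt2-1)\rho/\sqrt2$. The convex hull of the ball and the segment is a double cone. Since $\kappa_{n-1} \ge \kappa_n$ for $n \ge 6$, we obtain
\[
	g_\rho(w) \ge \frac{2(\sqrt2-1)}{n}\Bigl(\frac{\rho}{\sqrt2}\Bigr)^n\kappa_{n-1} \ge \frac{1}{2n}\Bigl(\frac{\rho}{\sqrt2}\Bigr)^n\kappa_n.
\]
Combining this with \eqref{eq:second-moment} and \eqref{eq:shift}, we get
\[
	\bigl|(v+\Lambda) \cap \sqrt2\rho B\bigr| \le 10n^7\bigl(\sqrt2\rho\bigr)^n \qquad \text{for every } v \in \R^n.
\]
Finally, let $\sqrt2 \le R \le 4$. One of our radii satisfies $R \le \sqrt2\rho \le (1+1/n)R$. Therefore
\[
	|(v+\Lambda) \cap RB| \le 10\ee\, n^7R^n \le n^8R^n
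\]
for $n \ge 28$, which is assertion (c).
\end{proof}

\end{document}
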